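\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\newcommand{\rr}{\mathbb{R}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Gev}{\mathcal{G}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Global Euler flows through fast splitting]{Global regularity of three-dimensional Euler flows\\ through fast splitting by a strain}
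\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which ambient linear flows rule out blow-up in the three-dimensional incompressible Euler equations. Rigid rotation is known to do so, through dispersion. We prove that every linear strain with two expanding directions does so too, although it stretches vorticity exponentially. For compactly supported initial vorticity in a suitable Gevrey class, of any size and with no symmetry, the solution is global and smooth once the amplitude of the strain is large enough. For the axisymmetric strain every Gevrey index $1<s<3$ is allowed. The vortex is flattened into a thin layer with a limiting profile. Its vorticity grows exponentially, while the velocity it induces decays exponentially. The mechanism is the fast splitting by which He and Tadmor prevented chemotactic collapse.
\end{abstract}

\maketitle
\tableofcontents

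\section{Introduction}

The Euler equations of an ideal incompressible fluid in $\rr^3$ state that the vorticity $\omega(x,t)$ is transported and stretched by the velocity $u(x,t)$,
\[
\pa_t\omega+u\cdot\na\omega=\omega\cdot\na u,\qquad \curl u=\omega,\qquad \dv u=0 .
\]
The last two relations determine $u$ only up to the gradient of a harmonic function $H$. Keeping this gradient, we obtain
\begin{equation}\label{euler}
\pa_t\omega+u\cdot\na\omega=\omega\cdot\na u,\qquad u=\bb+v,\qquad
v(x,t)=\frac1{4\pi}\int_{\rr^3}\omega(x',t)\times\frac{x-x'}{|x-x'|^3}\,dx',
\end{equation}
with a divergence free initial vorticity $\omega_0$. The ambient field $\bb=\na H$ is itself a steady Euler flow, and $v$ is the velocity induced by the vortex. The sum $u$ solves the Euler equations with no external force.

When $\bb\equiv0$, smooth solutions exist for a short time and persist as long as $\int_0^t|\omega|_\infty\,dt'$ is finite\footnote{We write $|f|_p$ for the $L^p$ norm of $f$, and $x_h=(x_1,x_2)$ for the horizontal part of $x\in\rr^3$.} \cite{BKM,MB}. Vortex stretching can produce a singularity: see, for example, \cite{Elg} for $C^{1,\alpha}$ velocities and \cite{CH} for smooth data in a cylinder. Most known global solutions rely on a symmetry that disables stretching. The main exception is found near rigid rotation. Guo, Pausader and Widmayer \cite{GPW} proved global existence for small, localized, axisymmetric perturbations of it, and Ren and Tian \cite{RT} removed the symmetry. By scaling, fast enough rotation therefore makes any sufficiently regular and localized perturbation global. These proofs rest on the dispersion of inertial waves.

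This leaves the following problem. \emph{Is there a linear steady flow other than rigid rotation, in particular one that stretches vorticity, whose large multiples force global regularity?} Straining flows look like poor candidates. They carry no waves, they amplify vorticity exponentially, and a hyperbolic stagnation point is a standard cause of linear instability \cite{FV,LH}. To our knowledge, global existence near a three-dimensional strain has been open even for arbitrarily small perturbations without symmetry. In this paper we answer the question affirmatively for every strain with two expanding directions.

Our starting point is the work of He and Tadmor \cite{HT} on the Patlak-Keller-Segel model. They kept the harmonic part of the chemical potential, took it to be a large quadratic, and showed that the resulting strain pulls a population apart faster than it can aggregate. With Zlato\v{s} they extended this to arbitrary mass and to quenching \cite{HTZ}. Two other related settings should be mentioned. A strain helps to stabilize the viscous Burgers vortex against small three-dimensional perturbations \cite{GM}, and a background that expands in all directions yields global compressible flows \cite{Gra}. In \eqref{euler} there is no diffusion, and incompressibility forces one direction to contract.

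\subsection{Fast splitting of a vortex}

We take $H=\frac A2\big(x_1^2+\alpha x_2^2-(1+\alpha)x_3^2\big)$, that is,
\begin{equation}\label{strain}
\bb(x)=A\,Sx,\qquad S:=\diag(1,\alpha,-1-\alpha),\qquad \alpha\geq1,\quad A>0 .
\end{equation}
Up to a rotation, every traceless symmetric matrix with two positive eigenvalues has the form $AS$.

A function belongs to the Gevrey class $\Gev^s$ if on each compact set it satisfies $|\pa^jf|\leq C^{|j|+1}(j!)^s$ for all multi-indices $j$. We write $\Gev^s_c$ for the compactly supported members. For $s>1$ this class is dense in $C_c^\infty$. By a \emph{smooth solution} of \eqref{euler} we mean a $C^\infty$ solution whose vorticity is supported in a fixed compact set on each compact time interval.

\begin{thm}\label{main}
Let $\alpha\geq1$ and
\begin{equation}\label{index}
1<s<s_\alpha:=\frac{2\alpha+1}{2\alpha-1}.
\end{equation}
Let $\omega_0\in\Gev^s_c(\rr^3;\rr^3)$ be divergence free and not identically zero. There exists $A_0=A_0(\omega_0,\alpha,s)$ such that, for every $A\geq A_0$, the Euler equations \eqref{euler},\eqref{strain} have a unique smooth solution for all $t\geq0$. It satisfies
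\begin{equation}\label{rates}
|v(t)|_\infty\leq C(1+At)e^{-At},\qquad C^{-1}e^{At}\leq|\omega(t)|_\infty\leq Ce^{\alpha At}.
\end{equation}
Moreover, there are a smooth function $g(X_h,t)$ and a nonzero profile $(Z_1^\infty,Z_2^\infty)\in C_c^\infty(\rr^3)$ with the following property. If
\[
\Phi_t(X):=\big(e^{At}X_1,\ e^{\alpha At}X_2,\ e^{-(1+\alpha)At}X_3+e^{At}g(X_h,t)\big),
\]
then for every $k$,
\begin{equation}\label{scatter}
\Big|\big(e^{-At}\omega_1,\,e^{-\alpha At}\omega_2,\,e^{-At}\omega_3\big)(\Phi_t(\cdot),t)-(Z_1^\infty,Z_2^\infty,0)\Big|_{C^k}+|g(t)|_{C^k}\leq C_ke^{-\sigma At}.
\end{equation}
The positive constants $C$, $C_k$ and $\sigma$ do not depend on $t$ or $A$.
\end{thm}

For the axisymmetric strain $\alpha=1$, the theorem covers $1<s<3$, and $|\omega(t)|_\infty$ is comparable to $e^{At}$. The data need not be axisymmetric. Several remarks are in order.

\begin{rmk}[Why a strong strain weakens self-induction]
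The strain multiplies lengths by $a_1=e^{At}$, $a_2=e^{\alpha At}$ and $a_3=(a_1a_2)^{-1}$. It raises the vorticity by a factor of at most $a_2$, but it spreads the vortex elements over an area $a_1a_2$. The second effect is the stronger one. Set $Q:=[-2,2]^3$.

\begin{lem}\label{layer}
Let $1\leq a_1\leq a_2$, $a_1a_2a_3=1$ and $\Lambda=\diag(a_1,a_2,a_3)$. Let $\Phi(X)=\Lambda X+a_1g(X_h)e_3$ with $|\na g|_\infty\leq\frac12$. If $\omega$ is supported in $\Phi(Q)$ and $|\omega|_\infty\leq a_2$, then the velocity $v$ that it induces satisfies
\[
|v|_\infty\leq Ca_1^{-1}\big(1+\log(a_2/a_3)\big).
\]
\end{lem}

\begin{proof}
The map $\Phi$ is a volume preserving bijection, and $|\Phi(X)-\Phi(X')|\geq\frac12|\Lambda(X-X')|$. Hence
\[
|v(\Phi(X))|\leq Ca_2\int_Q|\Lambda(X-X')|^{-2}dX' .
\]
For every interval $J$ of length at most $12$,
\begin{equation}\label{volume}
\big|\{z:\ |\Lambda z|\leq\ell,\ z_3\in J\}\big|\leq C\,\frac{\ell^2}{a_1a_2}\,\min\Big\{1,\frac{\ell}{a_3}\Big\}.
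\end{equation}
So the shell $|\Lambda(X-X')|\sim\ell$ contributes at most $C(a_1a_2)^{-1}\min\{1,\ell/a_3\}$ to the integral. We sum over dyadic $\ell\leq a_2$. The remaining region contributes at most $Ca_2^{-2}\leq C(a_1a_2)^{-1}$.
\end{proof}

Relative to the expanding frame, the horizontal speed is thus of order $a_1^{-2}$ up to a logarithm, which is integrable in time. Two difficulties remain. First, the layer may be displaced vertically by far more than its thickness $a_3$, so the frame has to follow it. This is the purpose of $g$, which plays the part of the moving center of mass in \cite{HT}. Second, the shear across the layer eventually exceeds $A$, so the nonlinearity is not a small Lipschitz perturbation of the strain.
\end{rmk}

\begin{rmk}[On the Gevrey class]
The following count is heuristic and is not used in the proof. Let $\alpha=A=1$. The layer has thickness $e^{-2t}$, and the velocity jump across it is of order $e^{-t}$. A ripple of initial wave number $N$ has wave number $Ne^{-t}$ at time $t$. It becomes subject to the Kelvin-Helmholtz instability when its wavelength exceeds the thickness, that is, when $e^{3t}\gtrsim N$. From then on it grows at the rate $Ne^{-2t}$. The total amplification is $\exp(cN^{1/3})$, which matches the condition $s<3$. We do not prove that \eqref{index} is necessary.
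\end{rmk}

\begin{rmk}[Stability]
If $\supp\omega_0\subset[-L,L]^3$, the threshold $A_0$ is a constant multiple of a Gevrey norm of $\omega_0(L\,\cdot)$; see \eqref{A0}. For a fixed amplitude the theorem therefore applies to all data in a ball of that norm. For these perturbations the strain is asymptotically stable in the uniform norm of the velocity. By \eqref{rates}, every one of them has exponentially growing vorticity.
\end{rmk}

\begin{rmk}[Scope and sources]
As in \cite{HT,GPW,RT}, the ambient field grows linearly, so $u$ has infinite energy. We say nothing about $\bb\equiv0$ or about strains with only one expanding direction. The stabilizing effect of stretching on vortex sheets and strips is known from linear theory \cite{MG,DHJS}. The analytic theory of sheets and thin layers on short time intervals goes back to \cite{SSBF,BP}. Energy estimates with a shrinking Gevrey radius are taken from \cite{LO}. Their use together with a change of coordinates that depends on the solution is modeled on \cite{BM}.
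\end{rmk}

Section 2 writes the equations in the frame of the layer and introduces a regularized problem. Section 3 contains the proof of Theorem \ref{main}. The routine proofs are collected in the appendix.

\section{Local existence}

\subsection{Formulation in the frame of the layer}\label{sec:frame}

Let $\supp\omega_0\subset[-L,L]^3$ and let $\mu>0$ be a parameter, to be chosen in Section \ref{sec:step3}. We replace $\omega$ by $(\mu A)^{-1}\omega(Lx,t/A)$ and $u$ by $(AL)^{-1}u(Lx,t/A)$. Then $\supp\omega_0\subset[-1,1]^3$, and \eqref{euler},\eqref{strain} become
\begin{equation}\label{transport}
\pa_t\omega+u\cdot\na\omega=\omega\cdot\na u,\qquad u=Sx+v,
\end{equation}
\begin{equation}\label{BS}
v(x,t)=\frac\mu{4\pi}\int\omega(x',t)\times k_0(x-x')\,dx',\qquad k_0(x):=\frac x{|x|^3}.
\end{equation}
From now on
\[
a_1=e^t,\qquad a_2=e^{\alpha t},\qquad a_3=e^{-(1+\alpha)t},\qquad
\Lambda=\diag(a_1,a_2,a_3),\qquad\Theta=\diag(a_1,a_2,a_1),
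\]
and
\[
\beta:=2+\alpha\ \leq\ \gamma:=1+2\alpha,\qquad \ep:=\frac{a_3}{a_1}=e^{-\beta t},\qquad \frac{a_2}{a_3}=e^{\gamma t}.
\]
Given a function $g(X_h,t)$, we use the volume preserving map
\[
\Phi_t(X):=\Lambda X+a_1g(X_h,t)e_3=\Theta\,\big(X_h,\ \ep X_3+g(X_h,t)\big).
\]
The unknowns in this frame are
\begin{equation}\label{unknowns}
Z:=\Theta^{-1}\omega\circ\Phi_t,\qquad U:=\Theta^{-1}v\circ\Phi_t,\qquad G:=\na_hg .
\end{equation}
We also need the pulled back vorticity and the velocity of the fluid relative to the frame,
\[
\Omega:=(D\Phi_t)^{-1}\omega\circ\Phi_t,\qquad W:=(D\Phi_t)^{-1}\big(u\circ\Phi_t-\pa_t\Phi_t\big).
\]

Fix three cut-off functions in $\Gev^s_c$:
\begin{itemize}
\item $\varphi(X_h)$ is supported in $[-3,3]^2$ and equals $1$ on $[-2,2]^2$;
\item $\chi(X_3)$ is supported in $[2,3]$ and has integral $1$;
\item $\chi_1(X_3)$ is supported in $[-3,3]$ and equals $1$ on $[-2,2]$.
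\end{itemize}
They define a vertical average and a vertical primitive,
\[
\overline f(X_h):=\varphi(X_h)\int\chi(\tau)f(X_h,\tau)\,d\tau,\qquad
\I f(X):=\chi_1(X_3)\int\chi(\tau)\int_\tau^{X_3}f(X_h,\tau')\,d\tau'd\tau .
\]
We let the frame move with the average flow just above the vortex:
\begin{equation}\label{surface}
\pa_tg+\overline U_h\cdot\na_hg+\beta g=\overline U_3,\qquad g(\cdot,0)=0 .
\end{equation}

\begin{lem}\label{frame}
Let $v$ and $\omega$ be smooth divergence free fields that satisfy \eqref{transport}, and let $g$ be a smooth solution of \eqref{surface}. Then
\begin{align}
\pa_tZ+W\cdot\na Z+\beta Z_3e_3&=\Omega\cdot\na U,\label{Zeq}\\
\pa_tG_j+\overline U_h\cdot\na_hG_j+\beta G_j&=\pa_j\overline U_3-\pa_j\overline U_h\cdot G,\qquad j=1,2,\label{Geq}
\end{align}
where
\begin{equation}\label{algebraic}
W_h=U_h,\qquad\Omega_h=Z_h,\qquad\Omega_3=\ep^{-1}(Z_3-G\cdot Z_h).
\end{equation}
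If in addition $\supp Z\subset Q$, then
\begin{equation}\label{hydro}
\Omega_3=-\I(\dv_hZ_h)\ \text{ on }\rr^3,\qquad W_3=-\I(\dv_hU_h)\ \text{ on }Q .
\end{equation}
\end{lem}

\begin{proof}
For a vector $Y$ we have $D\Phi_t\,Y=\Theta(Y_h,\ \ep Y_3+G\cdot Y_h)$. Also $S-\dot\Theta\Theta^{-1}=-\beta\,e_3\otimes e_3$. These two facts give \eqref{algebraic} and
\begin{equation}\label{W3}
\ep W_3=U_3-G\cdot U_h-\pa_tg-\beta g .
\end{equation}
By the chain rule and \eqref{transport},
\[
(\pa_t+W\cdot\na)(\Theta Z)=S\Theta Z+\Omega\cdot\na(\Theta U),
\]
which is \eqref{Zeq}. Differentiating \eqref{surface} gives \eqref{Geq}.

Since $\Phi_t$ preserves volume, $\dv\Omega=\dv W=0$. If $\supp Z\subset Q$, then $\Omega_3$ vanishes for $|X_3|\geq2$, and in particular on the support of $\chi$. By \eqref{surface} and \eqref{W3}, $\int\chi W_3\,dX_3=0$ wherever $\varphi=1$. Integrating $\pa_3\Omega_3=-\dv_hZ_h$ and $\pa_3W_3=-\dv_hU_h$ now gives \eqref{hydro}.
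\end{proof}

The second identity in \eqref{hydro} is the reason for the choice \eqref{surface}. It removes the large factor $\ep^{-1}$ from $W_3$ at the price of one derivative.

\subsection{The regularized equation and its continuation}

For $\delta\in(0,1]$ we replace \eqref{BS} by the vortex blob law
\begin{equation}\label{BSreg}
v(x,t)=\frac\mu{4\pi}\int\omega(x',t)\times k_\delta(x-x')\,dx',\qquad k_\delta(x):=\frac x{(|x|^2+\delta^2)^{3/2}}.
\end{equation}
This field is a curl, so Lemma \ref{frame} applies to it. The next two propositions are proved in the appendix.

\begin{pro}[Regularized solutions]\label{local}
Let $\omega_0\in\Gev^s_c$ be divergence free and supported in $[-1,1]^3$. The system \eqref{transport},\eqref{BSreg},\eqref{surface} has a solution $(\omega,g)$ on an interval $[0,T_\delta)$, of class $\Gev^s$ jointly in space and time. The vorticity is divergence free, and it is the push-forward of $\omega_0$ by the flow of $u$. The function $g(\cdot,t)$ is supported in $[-3,3]^2$. If $T_\delta<\infty$, then $|\omega(t)|_1+|\na g(t)|_\infty$ is unbounded on $[0,T_\delta)$.
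\end{pro}

\begin{pro}[Removing the regularization]\label{limit}
Suppose that $T_\delta=\infty$ and $\supp Z^\delta(t)\subset Q$ for all $\delta$ and $t$. Suppose also that $Z^\delta,g^\delta,\pa_tZ^\delta,\pa_tg^\delta$ are bounded in every spatial $C^k$ norm, uniformly in $\delta$ and $t$. Then along a sequence $\delta\to0$, the pair $(Z^\delta,g^\delta)$ converges in every $C^k$, locally uniformly in time. The limit defines, through \eqref{unknowns}, a global smooth solution of \eqref{transport},\eqref{BS}. There is no other smooth solution with the same initial data.
\end{pro}

\section{Proof of the main theorem}

\subsection{A plan in three steps}\label{sec:plan}

By \eqref{index} we may fix $\kappa$ with $1/s_\alpha<\kappa<1/s$. Put $\theta:=1-\kappa$. Since $1-1/s_\alpha=2/\gamma$, we have $\theta\gamma<2$. Hence we may fix $\theta_0\in(0,\theta)$ such that
\begin{equation}\label{sigma}
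\sigma:=2-(\theta+\theta_0)\gamma>0 .
\end{equation}
The notation $\lesssim$ hides constants that depend only on $\alpha,s,\kappa,\theta_0$ and the cut-offs. They never depend on $t$, $\delta$ or $\mu$.

We work with a regularized solution at times when $\supp Z\subset Q$. Equations \eqref{Zeq},\eqref{Geq} then involve $U$ only on $[-3,3]^3$, so we may truncate it. Let $\zeta\in C_c^\infty([-6,6]^3)$ equal $1$ on $[-5,5]^3$. From here on, $U$ and $W$ denote
\begin{equation}\label{Utrunc}
\begin{aligned}
U(X)&:=\frac\mu{4\pi}\,\Theta^{-1}\!\int\zeta(X-X')\,\big(\Theta Z(X')\big)\times k_\delta\big(\Phi_t(X)-\Phi_t(X')\big)\,dX',\\
W&:=\big(U_h,\ -\I(\dv_hU_h)\big).
\end{aligned}
\end{equation}
The new $U$ agrees with the old one on $[-3,3]^3$, and the new $W$ agrees with the old one on $Q$. Thus \eqref{Zeq}--\eqref{hydro} remain valid.

The fields $Z,\Omega,U,W$ are supported in $[-8,8]^3$, and $g,G,\overline U$ are functions of $X_h$ supported in $[-3,3]^2$. We regard all of them as functions on the torus $(\rr/32\mathbb Z)^3$. The period is large enough for \eqref{Utrunc} to hold on the torus as well, after the substitution $X'=X-z$ with $z\in[-6,6]^3$.

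For $\lambda\in[1,2]$ and $r\in[0,8]$ define
\[
\|f\|_r^2:=\sum_\xi\jp\xi^{2r}e^{2\lambda\jp\xi^\kappa}|\hat f(\xi)|^2,\qquad\jp\xi:=(1+|\xi|^2)^{1/2},
\]
and let $(\cdot,\cdot)_r$ be the corresponding inner product. These norms are translation invariant. They control every $C^k$ norm, and they are log-convex in $r$. The Fourier coefficients of a $\Gev^s$ function are $O(e^{-c|\xi|^{1/s}})$, and $\kappa<1/s$. So the norms of the cut-offs are finite, and the squared norms of $Z$ and $G$ are finite and continuously differentiable in time. We write
\[
r_\pm:=6\pm\frac\kappa2,\qquad\text{so that}\qquad r_-+1=r_++\theta,\qquad|(f,h)_6|\leq\|f\|_{r_-}\|h\|_{r_+}.
\]
The following standard estimates are proved in the appendix.

\begin{lem}\label{calculus}
There is $C_1\geq1$ such that, uniformly in $\lambda\in[1,2]$ and $r\in[0,8]$,
\begin{align}
\|fh\|_r&\leq C_1\big(\|f\|_r\|h\|_2+\|f\|_2\|h\|_r\big),\label{product}\\
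\|\overline f\|_r+\|\I f\|_r&\lesssim\|f\|_r .\label{ops}
\end{align}
For a real vector field $Y$ and a real function $f$,
\begin{equation}\label{comm}
|(Y\cdot\na f,f)_6|\lesssim\|Y\|_3\|f\|_{r_+}^2+\|Y\|_{r_-}\|f\|_3\|f\|_{r_+}.
\end{equation}
\end{lem}

Fix $c_0\in(0,1/(16C_1)]$ so small that $\|f\|_2\leq c_0$ implies $|f|_\infty\leq\frac18$.

The \emph{first step} is the key estimate. It sharpens Lemma \ref{layer} by showing that the induced velocity gains a fraction of a derivative, at a cost that is the same fraction of the aspect ratio $e^{\gamma t}$.

\begin{lem}\label{key}
Suppose that $\supp Z\subset Q$ and $\|Z\|_2,\|G\|_2\leq c_0$. For $r\in[2,7]$ and $\vartheta\in(0,1)$,
\begin{equation}\label{gain}
\|U\|_{r+\vartheta}\leq C_\vartheta\,\mu\,e^{(\vartheta\gamma-2)t}\big(\|Z\|_r+\|G\|_r\big),
\end{equation}
where $C_\vartheta$ is independent of $t,\delta,\mu,\lambda$ and $r$.
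\end{lem}

The \emph{second step} is an energy estimate. The equations need one derivative of $U$. Lemma \ref{key} supplies $\theta$ of it, with a coefficient that is still integrable in time. The remaining $\kappa=1-\theta$ is paid for by shrinking the radius,
\[
\lambda(t):=1+e^{-\sigma t}.
\]
With this radius we set
\[
\E^2:=\|Z\|_6^2+\|G\|_6^2,\qquad\D^2:=\|Z\|_{r_+}^2+\|G\|_{r_+}^2 .
\]
Note that $\E\leq\D$, and that $\E(0)=\|\omega_0\|_6$ with $\lambda=2$.

\begin{thm}\label{global}
There is $\mu_0>0$ with the following property. Let $\omega_0$ be as in Proposition \ref{local}, with $\E(0)\leq c_0/2$, and let $\mu\leq\mu_0$. Then $T_\delta=\infty$ for every $\delta\in(0,1]$. For all $t\geq0$ we have $\supp Z(t)\subset Q$, $\E(t)\leq c_0/2$, and
\begin{equation}\label{slow}
\|W\|_5+\|\pa_tZ+\beta Z_3e_3\|_4+\|\pa_tG+\beta G\|_4\lesssim\mu e^{-\sigma t}.
\end{equation}
\end{thm}

The \emph{third step} removes the regularization and derives the asymptotics.

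\subsection{Step 1 --- control of the induced velocity}

\begin{proof}[Proof of Lemma \ref{key}]
We first bound the kernel, as a function of $X$, for a fixed difference $z=X-X'\neq0$. Let $\rho:=|\Lambda z|$. Then
\[
R_z(X):=\Phi_t(X)-\Phi_t(X-z)=\Lambda z+\rho\,q_z(X)e_3,\qquad
q_z(X):=\frac{a_1}{\rho}\int_0^1z_h\cdot G(X-\tau z)\,d\tau .
\]
Since $a_1\leq a_2$, we have $a_1|z_h|\leq\rho$. Translation invariance gives
\begin{equation}\label{q}
\|q_z\|_r\leq\|G\|_r,\qquad\|q_z\|_2\leq c_0 .
\end{equation}

Let $q\in\mathbb C$ with $|q|\leq\frac14$, and put $R=\Lambda z+\rho qe_3$. Then $R\cdot R=\rho^2(1+2nq+q^2)$ for a real number $n$ with $|n|\leq1$. Hence
\[
\operatorname{Re}(R\cdot R+\delta^2)\geq\tfrac7{16}\rho^2 .
\]
It follows that $\rho^2k_\delta(R)$ and $\rho^3(\na k_\delta)(R)$ are holomorphic in $q$ and bounded on this disc, uniformly in $z$, $t$ and $\delta$. Their $j$-th Taylor coefficients are therefore $O(4^j)$. On the other hand, \eqref{product}, \eqref{q} and induction give, for $j\geq1$,
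\[
\|q_z^j\|_r\leq j\,(2C_1\|q_z\|_2)^{j-1}\|q_z\|_r\leq j\,8^{1-j}\|G\|_r .
\]
Summing the Taylor series, we obtain
\begin{equation}\label{kernel}
\rho^2\|k_\delta(R_z)\|_r+\rho^3\|(\na k_\delta)(R_z)\|_r\lesssim1+\|G\|_r .
\end{equation}
For $r=2$ the right side is bounded by a constant.

Next we decompose $U$ according to the distance between the interacting vortex elements. Take $\psi\in C_c^\infty([\frac12,2])$ with $\sum_{\ell\in2^{\mathbb Z}}\psi(\rho/\ell)=1$ for $\rho>0$. Define $U_\ell$ by inserting the factor $\psi(|\Lambda(X-X')|/\ell)$ into \eqref{Utrunc}. On the support of $\zeta$ we have $|\Lambda z|\lesssim a_2$, so $U_\ell=0$ unless $\ell\lesssim a_2$.

Substitute $X'=X-z$. For fixed $z$, the factors $\zeta$ and $\psi$ are constants. We apply Minkowski's inequality in $z$, followed by \eqref{product}, \eqref{kernel} and \eqref{volume}. The matrices $\Theta^{-1}$ and $\Theta$ have norms $a_1^{-1}$ and $a_2$. With $N_r:=\|Z\|_r+\|G\|_r$, this gives
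\begin{equation}\label{Ul}
\|U_\ell\|_r\lesssim\mu\,\frac{a_2}{a_1}\cdot\frac1{\ell^2}\cdot\frac{\ell^2}{a_1a_2}\min\Big\{1,\frac\ell{a_3}\Big\}N_r
=\frac{\mu}{a_1^2}\min\Big\{1,\frac\ell{a_3}\Big\}N_r .
\end{equation}

To estimate $\na U_\ell$, we differentiate in $X$ with $X'$ fixed, and only then substitute $X'=X-z$. No derivative falls on $Z$. A derivative of $\zeta\psi$ is $O(1+a_2/\ell)=O(a_2/\ell)$. A derivative of the kernel equals
\[
(\na k_\delta)(R_z)\,D\Phi_t(X),\qquad D\Phi_t=\Lambda+a_1e_3\otimes(G,0).
\]
By \eqref{kernel} and \eqref{product}, its norm is $\lesssim a_2\ell^{-3}(1+\|G\|_r)$, and it is $\lesssim a_2\ell^{-3}$ when $r=2$. No derivative of $G$ occurs. The argument for \eqref{Ul} thus gives
\[
\|U_\ell\|_{r+1}\lesssim\frac{a_2}\ell\cdot\frac{\mu}{a_1^2}\min\Big\{1,\frac\ell{a_3}\Big\}N_r .
\]
We interpolate with \eqref{Ul} and sum over dyadic $\ell$:
\[
\|U\|_{r+\vartheta}\lesssim\frac{\mu N_r}{a_1^2}\sum_{\ell\in2^{\mathbb Z}}\Big(\frac{a_2}\ell\Big)^{\vartheta}\min\Big\{1,\frac\ell{a_3}\Big\}
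\leq C_\vartheta\,\frac{\mu N_r}{a_1^2}\Big(\frac{a_2}{a_3}\Big)^\vartheta .
\]
The series converges at both ends because $0<\vartheta<1$. This is \eqref{gain}.
\end{proof}

\subsection{Step 2 --- global bounds for the regularized flow}

\begin{proof}[Proof of Theorem \ref{global}]
Let $T$ be the supremum of the times $t'<T_\delta$ such that
\begin{equation}\label{boot}
\supp Z(t)\subset Q,\qquad\E(t)\leq c_0\qquad\text{for }0\leq t\leq t' .
\end{equation}
By continuity $T>0$. We work on $[0,T)$.

\medskip\noindent
{\bf Estimating the velocities.}
Apply Lemma \ref{key} with $(r,\vartheta)=(6,\theta_0)$ and with $(r,\vartheta)=(r_+,\theta)$. Since $\E\leq1$,
\begin{equation}\label{Ubounds}
\|U\|_6\lesssim\mu e^{(\theta_0\gamma-2)t},\qquad\|U\|_{r_-+1}\lesssim\mu e^{(\theta\gamma-2)t}\,\D .
\end{equation}
By \eqref{ops}, the same bounds hold for $\overline U$. By \eqref{ops}, \eqref{Utrunc} and \eqref{sigma},
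\begin{equation}\label{Wbounds}
\|W\|_5\lesssim\mu e^{-\sigma t},\qquad\|W\|_{r_-}\lesssim\mu e^{-\sigma t}\,\D .
\end{equation}

\medskip\noindent
{\bf Estimating $\Omega$.}
There are two formulas for $\Omega_3$. The one in \eqref{hydro} loses a derivative, and the one in \eqref{algebraic} loses the factor $\ep^{-1}=e^{\beta t}$. They give
\begin{equation}\label{Olow}
\|\Omega\|_5\lesssim1,\qquad\|\Omega_3\|_{r_+-1}\lesssim\D,\qquad\|\Omega_3\|_{r_+}\lesssim e^{\beta t}\D .
\end{equation}
Now $r_-=\kappa(r_+-1)+\theta r_+$. Interpolating, and using $\Omega_h=Z_h$ and $\beta\leq\gamma$, we get
\begin{equation}\label{Ohigh}
\|\Omega\|_{r_-}\lesssim e^{\theta\gamma t}\,\D .
\end{equation}

\medskip\noindent
{\bf The energy inequality.}
Take the inner product $(\cdot,\cdot)_6$ of \eqref{Zeq} with $Z$, and of \eqref{Geq} with $G$. The terms that contain $\beta$ have a favorable sign, and we drop them. This gives
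\[
\frac12\frac d{dt}\E^2\leq\dot\lambda\,\D^2+I+II+III,
\]
where
\begin{align*}
I&:=|(W\cdot\na Z,Z)_6|+|(\overline U_h\cdot\na_hG,G)_6|,\\
II&:=|(\Omega\cdot\na U,Z)_6|,\\
III&:=\sum_{j=1,2}|(\pa_j\overline U_3-\pa_j\overline U_h\cdot G,\ G_j)_6| .
\end{align*}
For the transport terms, \eqref{comm}, \eqref{Ubounds} and \eqref{Wbounds} give
\[
I\lesssim\big(\|W\|_3+\|\overline U\|_3\big)\D^2+\big(\|W\|_{r_-}+\|\overline U\|_{r_-}\big)\E\D\lesssim\mu e^{-\sigma t}\D^2 .
\]
For the stretching term we use \eqref{product}, \eqref{Ubounds}, \eqref{Olow} and \eqref{Ohigh}:
\begin{align*}
II&\lesssim\big(\|\Omega\|_2\|U\|_{r_-+1}+\|\Omega\|_{r_-}\|U\|_3\big)\D\\
&\lesssim\mu\big(e^{(\theta\gamma-2)t}+e^{\theta\gamma t}e^{(\theta_0\gamma-2)t}\big)\D^2\lesssim\mu e^{-\sigma t}\D^2 .
\end{align*}
For the motion of the layer,
\[
III\lesssim\big(\|\overline U\|_{r_-+1}(1+\|G\|_2)+\|\overline U\|_3\|G\|_{r_-}\big)\D\lesssim\mu e^{-\sigma t}\D^2 .
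\]
Since $\dot\lambda=-\sigma e^{-\sigma t}$, we arrive at
\[
\frac12\frac d{dt}\E^2\leq(C\mu-\sigma)\,e^{-\sigma t}\,\D^2 .
\]
If $C\mu_0\leq\sigma$, then $\E$ is nonincreasing. Hence $\E\leq c_0/2$ on $[0,T)$.

\medskip\noindent
{\bf Closing the argument.}
The support of $Z$ is carried by the flow of $W$. By \eqref{Wbounds}, a particle moves a total distance of at most $C\mu/\sigma$ while it remains in $Q$. We decrease $\mu_0$ so that this distance is at most $\frac12$. Then $\supp Z\subset[-\frac32,\frac32]^3$ on $[0,T)$.

Both conditions in \eqref{boot} have been strictly improved, so $T=T_\delta$ by continuity. On $[0,T_\delta)$ we have $|\omega|_1\leq a_2|Z|_1\lesssim a_2$ and $|\na g|_\infty\leq\frac18$. Proposition \ref{local} then gives $T_\delta=\infty$.

Finally, \eqref{Zeq}, \eqref{Geq} and \eqref{product} yield
\begin{align*}
\|\pa_tZ+\beta Z_3e_3\|_4&\lesssim\|W\|_4\|Z\|_5+\|\Omega\|_4\|U\|_5,\\
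\|\pa_tG+\beta G\|_4&\lesssim\|\overline U\|_5(1+\|G\|_5).
\end{align*}
Together with \eqref{Ubounds}, \eqref{Wbounds} and \eqref{Olow}, this proves \eqref{slow}.
\end{proof}

\subsection{Step 3 --- return to the Euler equations}\label{sec:step3}

\begin{proof}[Proof of Theorem \ref{main}]
For the original datum $\omega_0$, with the norm taken at $\lambda=2$, set
\begin{equation}\label{A0}
\mu:=\frac{2\|\omega_0(L\,\cdot)\|_6}{c_0A},\qquad A_0:=\frac{2\|\omega_0(L\,\cdot)\|_6}{c_0\mu_0}.
\end{equation}
The normalized datum of Section \ref{sec:frame} then has norm $c_0/2$ and does not depend on $A$. If $A\geq A_0$, then $\mu\leq\mu_0$, and Theorem \ref{global} applies.

The norms control all derivatives, and $g$ is controlled by $G$ because its support is fixed. So the hypotheses of Proposition \ref{limit} hold. This gives existence and uniqueness of a global smooth solution. The bounds on $Z$ and $g$ derived below are uniform in $\delta$, so they pass to the limit. We continue in the normalized variables.

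\medskip\noindent
{\bf The limiting profile.}
Integrate \eqref{slow} in time, and recall that $\beta\geq3>\sigma$. For $t'\geq t$ and every $k$,
\[
|Z_h(t')-Z_h(t)|_{C^k}+|Z_3(t)|_{C^k}+|g(t)|_{C^k}\leq C_ke^{-\sigma t}.
\]
Hence $Z_h(t)$ converges to a smooth profile $Z_h^\infty$ supported in $Q$, and \eqref{scatter} follows.

\medskip\noindent
{\bf Growth of the vorticity.}
The upper bound follows from $|\omega|_\infty\leq a_2|Z|_\infty$. For the lower bound, let $Y_t$ be the flow of $W$. Cauchy's formula, written in the frame $\Phi_t$, reads
\[
\Omega(Y_t(y),t)=DY_t(y)\,\omega_0(y).
\]
By \eqref{slow}, $\int_0^\infty|\na W|_\infty\,dt\lesssim1$. Therefore $|\Omega(t)|_\infty\gtrsim|\omega_0|_\infty$. On the other hand, \eqref{hydro} and interpolation give
\[
|\Omega|_\infty\lesssim|Z_h|_{C^1}\lesssim|Z_h|_\infty^{1/2}|Z_h|_{C^2}^{1/2}\lesssim|Z_h|_\infty^{1/2}.
\]
So $|Z_h(t)|_\infty\gtrsim|\omega_0|_\infty^2>0$ for all $t$. It follows that $Z_h^\infty\not\equiv0$ and that $|\omega(t)|_\infty\geq a_1|Z_h(t)|_\infty\geq ce^t$.

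\medskip\noindent
{\bf Decay of the velocity.}
The vorticity is supported in $\Phi_t(Q)$ and is bounded by $a_2$, and $|\na g|_\infty\leq\frac18$. Lemma \ref{layer} gives $|v(t)|_\infty\lesssim\mu(1+t)e^{-t}$.

We now undo the normalization. The product $\mu A$ does not depend on $A$, so we obtain \eqref{rates} and \eqref{scatter} with constants independent of $A$.
\end{proof}

\appendix
\section{}

We use the following facts about Gevrey classes. For $s>1$, the class $\Gev^s$ contains the real-analytic maps and is closed under products and composition. The inverse of a $\Gev^s$ diffeomorphism is $\Gev^s$ \cite{Kom1}. The flow of a $\Gev^s$ vector field is $\Gev^s$ jointly in time and in the initial point \cite{Kom2}.

\subsection{Proof of Proposition \ref{local}}

Let $K=[-1,1]^3$. For $\Psi\in C^1(K;\rr^3)$ set
\[
v[\Psi](x):=\frac\mu{4\pi}\int_K\big(D\Psi(y)\,\omega_0(y)\big)\times k_\delta(x-\Psi(y))\,dy .
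\]
The kernel $k_\delta$ is holomorphic in the strip $|\operatorname{Im}x|<\delta/2$, and each of its derivatives is bounded there. So $\Psi\mapsto S\Psi+v[\Psi]\circ\Psi$ is a real-analytic vector field on $C^1(K;\rr^3)$, and it is Lipschitz on bounded sets. Let $\Psi_t$ be its integral curve with $\Psi_0=\mathrm{id}$, defined on a maximal interval $[0,T')$. It is analytic in $t$.

The field $v(x,t):=v[\Psi_t](x)$ is analytic in $(x,t)$ and divergence free, and it has a bounded gradient. The flow of $u=Sx+v$ is thus an analytic family of volume preserving diffeomorphisms of $\rr^3$. It extends $\Psi_t$, and we denote it by the same letter. Define $\omega$ by $\omega(\Psi_t(y),t)=D\Psi_t(y)\omega_0(y)$. This field is divergence free, compactly supported and of class $\Gev^s$. It solves \eqref{transport}, and a change of variables gives \eqref{BSreg}. Since $|v|_\infty+|\na v|_\infty\leq C_\delta\mu|\omega|_1$, Gronwall's inequality shows that $T'$ can be finite only if $|\omega(t)|_1$ is unbounded.

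To solve \eqref{surface}, consider the $\Gev^s$ vector field
\[
\mathcal U(y,t):=-\beta y_3e_3+\varphi(y_h)\int\chi(\tau)\,\Theta^{-1}v\big(\Theta(y+\ep\tau e_3),t\big)\,d\tau .
\]
Let $\Gamma_t$, for $t<T'$, be the image of the plane $\{y_3=0\}$ under its flow. Points of the plane with $y_h\notin\supp\varphi$ do not move, and no trajectory enters or leaves $\{y_h\notin\supp\varphi\}$.

Suppose that $\Gamma_t$ has no vertical tangent plane. Then its projection to the horizontal plane is a local diffeomorphism that equals the identity outside a compact set. Such a map is a diffeomorphism. Hence $\Gamma_t$ is the graph of a $\Gev^s$ function $g(\cdot,t)$ supported in $[-3,3]^2$. The graph moves with $\mathcal U$, so
\[
\pa_tg+\mathcal U_h\cdot\na_hg=\mathcal U_3\qquad\text{at }y=(X_h,g(X_h,t)).
\]
This is exactly \eqref{surface}.

Let $T_\delta$ be the first time at which a vertical tangent plane appears, and let $T_\delta=T'$ if there is none. Then $T_\delta>0$. If $T_\delta<T'$, then $|\na g(t)|_\infty$ is unbounded as $t\to T_\delta$. \qed

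\subsection{Proof of Proposition \ref{limit}}

The Arzel\`a-Ascoli theorem gives the convergence of $(Z^\delta,g^\delta)$ along a sequence. The inverse of $\Phi_t^\delta$ is explicit in terms of $g^\delta$. So $\omega^\delta=\Theta Z^\delta\circ(\Phi^\delta_t)^{-1}$ converges in $C([0,T];C^k)$ for all $T$ and $k$, with supports in a compact set that depends only on $T$. We have $|k_\delta|\leq|x|^{-2}$, and $k_\delta\to k_0$ almost everywhere. Hence the velocities converge locally in every $C^k$ to the field \eqref{BS}. We may therefore pass to the limit in the time-integrated form of \eqref{transport}. The equation itself then gives smoothness in time.

For uniqueness, let $u=Sx+v$ and $u'=Sx+v'$ be two smooth solutions with the same data, and let $d=v-v'$. The vorticity equation can be written $\pa_t\curl v=\curl(u\times\curl v)$, and $u\times\curl v$ has compact support. So $\pa_tv=\mathbb P(u\times\curl v)$, where $\mathbb P$ is the Leray projector. The same holds for $v'$. Therefore
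\[
\frac12\frac d{dt}|d|_2^2=\int d\cdot(u\times\curl d)\,dx=\int u\cdot\Big(d\cdot\na d-\frac12\na|d|^2\Big)dx=-\int d\cdot(d\cdot\na u)\,dx .
\]
The integration by parts is justified because $u=O(|x|)$, $d=O(|x|^{-2})$ and $\na d=O(|x|^{-3})$ at infinity. The gradient $\na u$ is bounded on compact time intervals, so Gronwall's inequality gives $d=0$. \qed

\subsection{Proof of Lemma \ref{calculus}}

Put $w(\xi):=e^{\lambda\jp\xi^\kappa}$. Since $\kappa<1$, we have $w(\xi)\leq w(\eta)w(\xi-\eta)$. Also $\jp\xi^r\lesssim\jp\eta^r+\jp{\xi-\eta}^r$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{l1}
\sum_\xi\jp\xi^jw(\xi)|\hat f(\xi)|\lesssim\|f\|_{j+2},\qquad j=0,1 .
\end{equation}
Young's inequality for convolutions now gives \eqref{product}.

The Fourier coefficient of $\int\chi f\,dX_3$ at $\xi_h$ is a constant multiple of $\sum_{\xi_3}\hat\chi(-\xi_3)\hat f(\xi_h,\xi_3)$. The weights increase with $|\xi_3|$, so this averaging is bounded in each norm by Cauchy-Schwarz. Multiplication by $\varphi$, $\chi_1$ or $X_3\chi_1$ is bounded as well, because $\jp\xi^rw(\xi)\lesssim\jp\eta^rw(\eta)\jp{\xi-\eta}^rw(\xi-\eta)$. This proves the bound for $\overline f$.

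Next write $f=f_0(X_h)+\pa_3F$, where $f_0$ is the vertical mean of $f$ and $F$ is periodic with vertical mean zero. Then $\|f_0\|_r+\|F\|_r\lesssim\|f\|_r$, and
\[
\I f=\chi_1(X_3)\Big[F-\int\chi F\,dX_3+\Big(X_3-\int\tau\chi(\tau)\,d\tau\Big)f_0\Big].
\]
This completes the proof of \eqref{ops}.

For \eqref{comm}, let $m(\xi):=\jp\xi^6w(\xi)$, and let $\mathcal M$ be the Fourier multiplier with symbol $m$. Up to the normalization of the inner product,
\[
(Y\cdot\na f,f)_6=\int[\mathcal M,Y\cdot\na]f\ \mathcal Mf\,dX-\frac12\int\dv Y\,|\mathcal Mf|^2dX .
\]
The last term is $\lesssim\|Y\|_3\|f\|_6^2$. The first is bounded by a constant times
\[
\sum_{\xi,\eta}|m(\xi)-m(\eta)|\,|\eta|\,|\hat Y(\xi-\eta)|\,|\hat f(\eta)|\,m(\xi)|\hat f(\xi)| .
\]
We distinguish two regions.

If $|\xi-\eta|\leq\frac12\jp\eta$, then $\jp\xi\sim\jp\eta$. Since $|\na m|\lesssim\jp\cdot^{\kappa-1}m$, the mean value theorem gives
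\[
|m(\xi)-m(\eta)|\,|\eta|\lesssim\jp{\xi-\eta}w(\xi-\eta)\cdot\jp\eta^{\kappa/2}m(\eta)\cdot\jp\xi^{\kappa/2}.
\]
By \eqref{l1} and Young's inequality, this region contributes $\lesssim\|Y\|_3\|f\|_{r_+}^2$.

If $|\xi-\eta|>\frac12\jp\eta$, then $\jp\xi\leq3|\xi-\eta|$. Hence
\[
m(\xi)|\eta|\lesssim\jp{\xi-\eta}^{r_-}w(\xi-\eta)\cdot\jp\eta w(\eta)\cdot\jp\xi^{\kappa/2},\qquad m(\eta)|\eta|\leq2|\xi-\eta|\,m(\eta).
\]
This region contributes $\lesssim\|Y\|_{r_-}\|f\|_3\|f\|_{r_+}+\|Y\|_3\|f\|_6^2$. \qed

\end{document}
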